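\documentclass[oneside]{amsart}

\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage{thm-restate}

\newcommand{\tp}{\operatorname{tp}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\NSOP}{\mathrm{NSOP}}
\newcommand{\bM}{\mathbb M}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eqL}{\equiv^{\mathrm L}}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}%
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{G-Compactness of \texorpdfstring{NSOP$_1$}{NSOP1} Theories}
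\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A first-order theory is G-compact if equality of Lascar strong types is type-definable. Kim and Pillay proved that simple theories are G-compact. Dobrowolski, Kim, and Ramsey extended this to those $\NSOP_1$ theories which satisfy the existence axiom for forking, an axiom which Mutchnik later showed can fail in $\NSOP_1$ theories. We prove that every $\NSOP_1$ theory is G-compact: over any set of parameters, Lascar strong types have diameter at most two. In place of the missing Morley sequences we use \emph{optimal sequences}, which we obtain by transferring the optimal presentations of Feller and Pinsker from Ramsey structures to arbitrary theories. Optimal sequences exist over every set in every theory. As a second application, we show in ZFC that every type has a total Morley sequence for bounded ultraimaginary independence, which Hanson had derived from an Erd\H{o}s cardinal.
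\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a complete first-order theory and let $A$ be a set of parameters. Two tuples have the same \emph{Lascar strong type} over $A$ if one can be moved to the other in finitely many steps, each of which preserves the type over some model containing $A$. The least number of steps needed is their \emph{Lascar distance}. In an algebraically closed field, for instance, a Lascar strong type over $A$ is just a type over the algebraic closure of $A$. Lascar~\cite{Lascar} introduced these notions, along with a Galois group of the theory, when asking to what extent a theory can be recovered from its category of models; see~\cite{LascarICM} for their role in the study of automorphism groups.

The theory $T$ is \emph{G-compact} if having the same Lascar strong type is a type-definable relation, for tuples of every length and over every set. In that case its Galois groups are compact Hausdorff groups. This is not automatic. Casanovas, Lascar, Pillay, and Ziegler~\cite{CLPZ} built a counterexample out of circular orders, and Ivanov~\cite{Ivanov} found an $\omega$-categorical one. Newelski~\cite{NewelskiDiameter} showed that a Lascar strong type is type-definable precisely if its diameter is finite. Proving G-compactness therefore amounts to shortening long chains of steps.

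\subsection{Lascar strong types and generic position}

The known methods for shortening such chains rely on a way of putting tuples in generic position over $A$. In simple theories this is done by non-forking, and G-compactness is a consequence of the independence theorem of Kim and Pillay~\cite{KimPillay}. In $\mathrm{NTP}_2$ theories the same conclusion holds over sets over which no type forks~\cite{BYC}, and in amenable theories one can use invariant measures~\cite{HKP}.

The class of $\NSOP_1$ theories of D\v{z}amonja and Shelah~\cite{DzamonjaShelah} properly contains the simple theories. It also contains, for example, infinite-dimensional vector spaces over algebraically closed fields with a generic bilinear form, $\omega$-free PAC fields, and generic parametrised equivalence relations. Kaplan and Ramsey~\cite{KaplanRamsey} showed that much of simplicity theory survives in this class, including the independence theorem, as long as one works over \emph{models}. Over a model, however, Lascar strong types are just types. To reach arbitrary sets, Dobrowolski, Kim, and Ramsey assumed the \emph{existence axiom}, which says that no type forks over its own domain and thereby provides Morley sequences over every set.

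\begin{theorem}[Dobrowolski, Kim, and Ramsey~\cite{DKR}]\label{thm:DKR}
Every $\NSOP_1$ theory which satisfies the existence axiom is G-compact.
\end{theorem}

They asked whether the existence axiom holds in all $\NSOP_1$ theories. Mutchnik~\cite{MutchnikExistence} showed that it does not. This closed the expected route to the following question, which to our knowledge has remained open.

\begin{question}\label{q:main}
Is every $\NSOP_1$ theory G-compact?
\end{question}

\subsection{Sequences based on a set}\label{sect:based}

A substitute for Morley sequences which makes no mention of forking goes back to Shelah~\cite{Shelah}. Call two infinite sequences \emph{adjacent over $A$} if one of their two concatenations is $A$-indiscernible. We say that an $A$-indiscernible sequence $I$ is \emph{based on $A$} if every sequence with the same Lascar strong type over $A$ can be reached from $I$ by a finite chain of sequences in which consecutive members are adjacent over $A$. Hanson identified these sequences as the total Morley sequences for bounded ultraimaginary independence $\ind^{\mathrm{bu}}$, a relation which makes sense in every theory.

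\begin{theorem}[Hanson~\cite{Hanson}]\label{thm:Hanson}
An infinite $A$-indiscernible sequence is a total $\ind^{\mathrm{bu}}$-Morley sequence over $A$ if and only if it is based on $A$.
\end{theorem}

He also proved that every tuple is the first term of such a sequence, provided that there is a sufficiently large Erd\H{o}s cardinal. He left open whether a large cardinal is needed.

\subsection{Optimal presentations}

Our approach comes from constraint satisfaction. In order to compute model-complete cores of reducts of finitely bounded homogeneous Ramsey structures, Feller and Pinsker~\cite{FellerPinsker}, building on~\cite{MottetPinsker}, choose an endomorphism whose range meets an \emph{inclusion-minimal set of orbits}. The structure obtained from this range is \emph{optimally presented}: no further endomorphism can avoid any of the orbits that are left. As a result, two optimally presented structures which map into each other are isomorphic. Minimality thus turns a one-sided comparison into a two-sided one.

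This mechanism needs neither a finite language nor the Ramsey property. Given a tuple $a$ and a model $M$, we record which formulas $\varphi(a;y)$ have a solution in $M$; these take the place of the orbits met by the range. If this set of formulas is inclusion-minimal, then every model which shows no other formulas has to show all of them. We use the idea of~\cite{FellerPinsker} rather than any of its theorems. The sets of formulas in question are the classes of the fundamental order of Lascar and Poizat~\cite{LascarPoizat}, and the minimal ones correspond to almost periodic types, which Newelski~\cite{NewelskiDynamics} brought into model theory.

\subsection{Our contributions}

\subsubsection{Lascar strong types}
Our main result answers Question~\ref{q:main}, with the same bound as in simple theories.

\begin{restatable}{theorem}{MainThm}\label{thm:main}
Let $T$ be $\NSOP_1$, let $A$ be any set, and let $a,a'$ be possibly infinite tuples with the same Lascar strong type over $A$. Then their Lascar distance over $A$ is at most $2$. In particular, $T$ is G-compact.
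\end{restatable}

It follows that the connected components $G^{00}_A$ and $G^{000}_A$ of a definable group coincide in every $\NSOP_1$ theory (Corollary~\ref{cor:groups}).

\subsubsection{Optimal sequences}
We call an $A$-indiscernible sequence of models \emph{optimal} if its position relative to its own continuation is minimal in the above sense; see Definition~\ref{def:optimal}. Unlike Morley sequences, optimal sequences are always available.

\begin{restatable}{theorem}{ExistenceThm}\label{thm:existence}
Let $T$ be any theory, and let $b$ enumerate a model containing $A$. Then there is an optimal sequence over $A$ with first term $b$.
\end{restatable}

In $\NSOP_1$ theories they satisfy an independence theorem over arbitrary sets. We write $I+J$ for concatenation.

\begin{restatable}{theorem}{IndependenceThm}\label{thm:independence}
Let $T$ be $\NSOP_1$, and let $I,J$ be optimal sequences over $A$ such that $I+J$ is $A$-indiscernible. Let $a,a'$ have the same Lascar strong type over $A$, and suppose that $I$ is $Aa$-indiscernible and $J$ is $Aa'$-indiscernible. Then there is $a''$ with $a''\equiv_{AI}a$ and $a''\equiv_{AJ}a'$.
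\end{restatable}

\subsubsection{Removing the large cardinal}
Optimal sequences over $A$ turn out to be based on $A$, with a linear bound on the length of the chains. This settles the question from Section~\ref{sect:based}: the following is a theorem of ZFC.

\begin{restatable}{theorem}{BasedThm}\label{thm:based}
Let $T$ be any theory, $A$ a set, and $a$ a tuple. There is an $A$-indiscernible sequence $I$ with first term $a$ such that every sequence at Lascar distance at most $n$ from $I$ over $A$ can be reached from $I$ in at most $4n$ steps of adjacency over $A$. In particular, $I$ is a total $\ind^{\mathrm{bu}}$-Morley sequence over $A$.
\end{restatable}

\subsection{Discussion}
The assumption that $T$ is $\NSOP_1$ is used only in the proof of Lemma~\ref{lem:amalgam}, and there only over a model. Some assumption is necessary by~\cite{CLPZ}, but the example given there has the strict order property. We do not know whether every theory without the strict order property is G-compact. By Mutchnik's theorem that $\NSOP_2$ and $\NSOP_1$ coincide~\cite{MutchnikNSOP2}, our results apply to $\NSOP_2$ theories as well.

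Theorem~\ref{thm:independence} does not amount to a full theory of Kim-independence over arbitrary sets, as developed in~\cite{DKR} under the existence axiom. In particular, we do not know whether, in an $\NSOP_1$ theory, a formula which divides along one optimal sequence must divide along all of them.

\subsection{Organization of the paper}
Section~\ref{sect:prelims} fixes notation and states the results we quote. Section~\ref{sect:classes} sets up the minimality principle. In Section~\ref{sect:optimal} we construct optimal sequences and establish their two main properties; up to this point the theory is arbitrary. Section~\ref{sect:lascar} treats $\NSOP_1$ theories and contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:independence}. Theorem~\ref{thm:based} is deduced in Section~\ref{sect:hanson}.

\section{Preliminaries}\label{sect:prelims}

Our general reference for model theory is~\cite{TentZiegler}.

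\subsection{Types and finite satisfiability}

We work in a monster model $\bM$ of a complete theory $T$. Sets and tuples are small, tuples may be infinite, and a \emph{model} is a small elementary substructure of $\bM$. Unions are written by juxtaposition, and $a\equiv_B a'$ means $\tp(a/B)=\tp(a'/B)$. Sets are enumerated when needed. A tuple which has the same type as an enumeration of a model again enumerates a model.

A partial type is \emph{finitely satisfiable} in a model $M$ if each of its finite subsets has a solution in $M$. Such a partial type extends to a complete type over any larger set, even over $\bM$, which is still finitely satisfiable in $M$. We shall repeatedly use the following immediate consequence of the definition.
\begin{equation}\label{eq:split}
\parbox{0.85\textwidth}{If $M\subseteq C$, the type $\tp(D/C)$ is finitely satisfiable in $M$, and $c\equiv_M c'$ are tuples from $C$, then $c\equiv_D c'$.}
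\end{equation}
In particular, a global type which is finitely satisfiable in $M$ is $M$-invariant.

\subsection{Indiscernible sequences}

Sequences are indexed by $\omega$ unless we say otherwise. A $B$-indiscernible sequence can be extended to a $B$-indiscernible sequence of any larger ordinal length. A sequence $I^*$ is \emph{modelled on $I$ over $B$} if every formula over $B$ which holds for an increasing tuple from $I^*$ also holds for some increasing tuple from $I$. If $I$ is indiscernible over some $C\subseteq B$, then this implies $I^*\equiv_C I$. The next lemma collects the usual consequences of the theorems of Ramsey and of Erd\H{o}s and Rado.

\begin{lemma}[{see~\cite[Lemmas~5.1.3 and~7.2.12]{TentZiegler}}]\label{lem:extraction}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For every sequence $I$ and set $B$ there is a $B$-indiscernible sequence modelled on $I$ over $B$.
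\item For every infinite cardinal $\kappa$ there is a cardinal $\lambda$ with the following property. Let $(b_\alpha)_{\alpha<\lambda}$ be tuples of the same length, at most $\kappa$, in a structure whose language has size at most $\kappa$. Then some elementary extension contains an indiscernible sequence such that each finite increasing tuple from it has the same type as some increasing tuple from $(b_\alpha)_{\alpha<\lambda}$.
\end{enumerate}
\end{lemma}

By~(i), every $A$-indiscernible sequence is indiscernible over some model containing $A$.

Let $q$ be a global $M$-invariant type. A \emph{Morley sequence in $q$ over $M$} is a sequence $(b_i)$, of any ordinal length, in which each $b_i$ realises the restriction of $q$ to $Mb_{<i}$. Such a sequence is $M$-indiscernible, and the Morley sequences in $q$ of a given length are precisely the realisations of one complete type over $M$. For length $\omega$, this type is the restriction to $M$ of a global $M$-invariant type $q^{(\omega)}$. A Morley sequence in $q^{(\omega)}$ is the same as a Morley sequence in $q$ cut into consecutive blocks of length $\omega$.

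\subsection{Lascar strong types}

We write $d_A(a,a')\leq n$ if there are tuples $a=a_0,\dots,a_n=a'$ and models $M_i\supseteq A$ with $a_i\equiv_{M_i}a_{i+1}$ for all $i<n$, and we write $a\eqL_A a'$ if this holds for some $n$. Equivalently, $a'=f(a)$ for some \emph{strong automorphism} $f$ over $A$, that is, a product of automorphisms each of which fixes some model containing $A$ pointwise. The following facts are standard; see~\cite{CLPZ}.
\begin{itemize}
\item The relation $\eqL_A$ is the finest $A$-invariant equivalence relation with boundedly many classes.
\item For each $n$, the relation $d_A(x,x')\leq n$ is type-definable over $A$.
\item Any two terms of an $A$-indiscernible sequence have the same Lascar strong type over $A$.
\end{itemize}
If $I+J$ is $A$-indiscernible, then $I$ and $J$ begin an $A$-indiscernible sequence of sequences, and so $I\eqL_A J$.

\subsection{Kim-independence}

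The theory $T$ is $\NSOP_1$ if there are no formula $\varphi(x;y)$ and tuples $(c_\eta)_{\eta\in 2^{<\omega}}$ such that the formulas $\varphi(x;c_\eta)$ are consistent along every branch, while $\varphi(x;c_{\eta 1})\wedge\varphi(x;c_\nu)$ is inconsistent whenever $\nu$ extends $\eta 0$. This property is not affected by naming parameters.

A formula $\varphi(x;b)$ \emph{Kim-divides} over a model $M$ if there are a global $M$-invariant type $r\supseteq\tp(b/M)$ and a Morley sequence $(b_i)_{i<\omega}$ in $r$ over $M$ such that $\{\varphi(x;b_i)\mid i<\omega\}$ is inconsistent. In $\NSOP_1$ theories Kim-forking coincides with Kim-dividing~\cite{KaplanRamsey}, and we write $a\ind^K_M b$ if no formula in $\tp(a/Mb)$ Kim-divides over $M$. This is the case, for example, if $\tp(a/Mb)$ extends to a global $M$-invariant type.

\begin{theorem}[Kaplan and Ramsey~\cite{KaplanRamsey}]\label{thm:KR}
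Let $T$ be $\NSOP_1$ and let $M$ be a model.
\begin{enumerate}[label=(\roman*)]
\item If $\varphi(x;b)$ Kim-divides over $M$, then this is witnessed by every global $M$-invariant type extending $\tp(b/M)$.
\item If $a\ind^K_M b$, then $b\ind^K_M a$.
\item If $a\equiv_M a'$, $a\ind^K_M b$, $a'\ind^K_M c$, and $b\ind^K_M c$, then there is $a''$ with $a''\equiv_{Mb}a$ and $a''\equiv_{Mc}a'$.
\end{enumerate}
\end{theorem}

By compactness, these statements apply to infinite tuples as well.

\medskip

\emph{From now on we add constants for the elements of $A$ to the language.} Thus every model contains $A$, and we drop $A$ from the notation.

\section{On minimal classes}\label{sect:classes}

\subsection{Copying configurations into a model}

\begin{definition}[cf.~\cite{LascarPoizat}]
Let $a$ be a tuple, corresponding to variables $x$, and let $B$ be a set. We write $\cl(a/B)$ for the set of all formulas $\varphi(x;y)$ without parameters such that $\varphi(a;b)$ holds for some finite tuple $b$ from $B$. A \emph{class} is a set of the form $\cl(a/M)$ where $M$ is a model. It is \emph{minimal} if it does not properly contain another class in the same variables $x$.
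\end{definition}

The tuple $y$ may be empty, so $\cl(a'/B')\subseteq\cl(a/B)$ implies $a'\equiv a$. If $\tp(D/Ma)$ is finitely satisfiable in $M$, then $\cl(a/D)\subseteq\cl(a/M)$. The following lemma is a converse to this observation.

\begin{lemma}\label{lem:copy}
Let $M$ be a model and suppose that $\cl(a'/B)\subseteq\cl(a/M)$. Let $D\supseteq B$ and $C$ be sets. Then there is $D'\equiv D$ such that $\tp(D'/MaC)$ is finitely satisfiable in $M$ and $aB'\equiv a'B$, where $B'$ is the part of $D'$ corresponding to $B$.
\end{lemma}
\begin{proof}
Consider the partial type, in variables for the elements of $D$, which expresses that $D'\equiv D$ and $aB'\equiv a'B$. It suffices to show that it is finitely satisfiable in $M$. A finite part of it is implied by a formula $\varphi(a;y)\wedge\psi(y,z)$, where $\varphi(a';b)$ and $\psi(b,d)$ hold for the corresponding tuples $b$ from $B$ and $d$ from $D\setminus B$. The formula $\varphi(x;y)\wedge\exists z\,\psi(y,z)$ belongs to $\cl(a'/B)$, and hence to $\cl(a/M)$. So it holds for $a$ and some tuple from $M$, and as $M$ is a model it also contains a witness for $z$.
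\end{proof}

\begin{corollary}\label{cor:extension}
Let $\fc$ be a class, let $\cl(a/B)\subseteq\fc$, and let $D\supseteq B$. Then there is $D'\equiv_B D$ with $\cl(a/D')\subseteq\fc$. Equivalently, there is $a'\equiv_B a$ with $\cl(a'/D)\subseteq\fc$. In particular, there is a model $N\supseteq B$ with $\cl(a/N)\subseteq\fc$.
\end{corollary}
\begin{proof}
Write $\fc=\cl(a_0/M)$. By Lemma~\ref{lem:copy} there is $D_0\equiv D$ with $\cl(a_0/D_0)\subseteq\fc$ and $a_0B_0\equiv aB$, where $B_0\subseteq D_0$ corresponds to $B$. Let $D'$ be the image of $D_0$ under an automorphism sending $a_0B_0$ to $aB$. For the last statement, take $D$ to be a model.
\end{proof}

\subsection{The minimality principle}

\begin{lemma}\label{lem:minimal}
Let $M$ be a model.
\begin{enumerate}[label=(\roman*)]
\item Every class contains a minimal class.
\item If $\cl(ab/M)$ is minimal, then so is $\cl(a/M)$.
\item If $a$ is the increasing union of subtuples $a_n$ and every $\cl(a_n/M)$ is minimal, then so is $\cl(a/M)$.
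\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $(\cl(a_i/M_i))_{i}$ be a decreasing chain of classes. For each $i$, take a model containing $M_ia_i$ and expand it by a predicate for $M_i$ and by constants for $a_i$. Form the ultraproduct along an ultrafilter containing all final segments of the chain. This yields a tuple $a$ and a model $N$ such that every formula in $\cl(a/N)$ lies in $\cl(a_i/M_i)$ for cofinally many $i$, and hence for all $i$. So Zorn's lemma applies.

(ii) Let $N$ be a model with $\cl(a'/N)\subseteq\cl(a/M)$. By Lemma~\ref{lem:copy} there is a model $N'$ such that $aN'\equiv a'N$ and $\tp(N'/Mab)$ is finitely satisfiable in $M$. Then $\cl(ab/N')\subseteq\cl(ab/M)$, and equality holds by minimality. Hence $\cl(a'/N)=\cl(a/N')=\cl(a/M)$.

(iii) A class contained in $\cl(a/M)$ agrees with it on formulas in the variables of $a_n$, for each $n$. Every formula is of this kind for some $n$.
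\end{proof}

The next statement is our counterpart to the defining property of optimal presentations in~\cite{FellerPinsker}. It says that a configuration which is permitted by a minimal class cannot be avoided by any model.

\begin{corollary}\label{cor:unavoidable}
Let $\fc$ be a minimal class and let $N$ be a model. Suppose that $\cl(a/N)\subseteq\fc$ and $\cl(a/B)\subseteq\fc$. Then for every set $C$ there is $B'\equiv_a B$ such that $\tp(B'/NaC)$ is finitely satisfiable in $N$.
\end{corollary}
\begin{proof}
By minimality, $\cl(a/N)=\fc\supseteq\cl(a/B)$. Apply Lemma~\ref{lem:copy} with $D=B$.
\end{proof}

\section{On optimal sequences}\label{sect:optimal}

For sequences $J,K$ we write $J\lhd K$ if $J+K$ is indiscernible. In that case $J\equiv K$, the type of $J+K$ is determined by that of $J$, and each of the two sequences is indiscernible over the other.

\begin{definition}\label{def:optimal}
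An indiscernible sequence $I$ is \emph{optimal} if its terms enumerate models and $\cl(I/K)$ is a minimal class for some, equivalently every, sequence $K$ with $I\lhd K$.
\end{definition}

\begin{example}
In the theory of $(\mathbb Q,<)$, let $I$ be a sequence of enumerated models, all of the same type, each of which lies entirely below the next. If $I\lhd K$, then $\cl(I/K)$ consists of the formulas satisfied by $I$ together with a tuple lying above it. Every model lying above $I$ shows all of these formulas, so $I$ is optimal.
\end{example}

\subsection{Constructing optimal sequences}

A limit of minimal classes need not be minimal, so Ramsey's theorem is not enough to make a sequence indiscernible while keeping its class minimal. We therefore build a long sequence and extract exact types from it. At each step the new term is taken from inside the current model, after which the class is made minimal again.

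\ExistenceThm*
\begin{proof}
Let $\lambda$ be given by Lemma~\ref{lem:extraction}(ii) for $\kappa=|T|+|b|$. By induction on $\beta\leq\lambda$ we construct a minimal class $\fc_\beta=\cl(b_{<\beta}/M)$, where $M$ is a model and $b_{<\beta}=(b_\alpha)_{\alpha<\beta}$ consists of realisations of $\tp(b)$, such that
\begin{equation}\label{eq:tower}
\cl\bigl(b_{<\alpha}/M\,b_{[\alpha,\beta)}\bigr)\subseteq\fc_\alpha\qquad\text{for all }\alpha<\beta.
\end{equation}
Only the classes are kept from one stage to the next; the tuples and the model may change.

Observe that condition~\eqref{eq:tower} passes to smaller classes. That is, if it holds for $b_{<\beta}$ and $M$, and if $\cl(b'_{<\beta}/M')\subseteq\cl(b_{<\beta}/M)$, then it holds for $b'_{<\beta}$ and $M'$. Indeed, if $\varphi(b'_{<\alpha};m',b'_{[\alpha,\beta)})$ holds for some $m'$ from $M'$, then $\varphi(b_{<\alpha};m,b_{[\alpha,\beta)})$ holds for some $m$ from $M$, and so $\varphi\in\fc_\alpha$. Moreover, $b'_{<\beta}\equiv b_{<\beta}$. By Lemma~\ref{lem:minimal}(i), at each stage it is therefore enough to find $b_{<\beta}$ and $M$ satisfying~\eqref{eq:tower}, without regard to minimality. For $\beta=0$ there is nothing to do.

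Suppose that $\fc_\beta=\cl(b_{<\beta}/M)$ has been constructed. By Corollary~\ref{cor:extension} we may enlarge $M$, without changing the class, so that it contains a realisation $b_\beta$ of $\tp(b)$. Since $b_\beta$ lies in $M$, adding it to the parameters has no effect. Hence $b_{<\beta+1}$ and $M$ satisfy~\eqref{eq:tower}: for $\alpha<\beta$ by the observation, and for $\alpha=\beta$ by the choice of $M$.

Let $\beta$ be a limit ordinal. As in the proof of Lemma~\ref{lem:minimal}(i), take the ultraproduct of the data from the stages $\gamma<\beta$ along an ultrafilter containing all final segments of $\beta$. This yields a sequence $b_{<\beta}$ and a model $M$. A formula in the left-hand side of~\eqref{eq:tower} mentions only finitely many terms of the sequence. It therefore belongs to the corresponding set at some stage $\gamma>\alpha$, and hence to $\fc_\alpha$. This completes the construction.

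Now let $b_{<\lambda}$ and $M$ be the data of the last stage. For $\alpha<\lambda$ we have
\[
\cl(b_{<\alpha}/M)\subseteq\cl(b_{<\alpha}/M\,b_{[\alpha,\lambda)})\subseteq\fc_\alpha ,
\]
and both inclusions are equalities since $\fc_\alpha$ is minimal. Together with Lemma~\ref{lem:minimal}(ii), this shows that for every finite increasing tuple $uv$ of terms of $b_{<\lambda}$,
\begin{equation}\label{eq:finite}
\cl(u/Mv)=\cl(u/M),\quad\text{and this class is minimal.}
\end{equation}
Take a model containing $Mb_{<\lambda}$ and expand it by a predicate for $M$. Both sets in~\eqref{eq:finite} are determined by the type of $uv$ in this expansion. We apply Lemma~\ref{lem:extraction}(ii) to the expansion and extend the resulting sequence to length $\omega+\omega$, keeping it indiscernible in the expanded language. After embedding everything into $\bM$, we have an indiscernible sequence $I+K$ of realisations of $\tp(b)$ and a model $M'$ such that~\eqref{eq:finite} holds, with $M'$ in place of $M$, for all finite increasing tuples $uv$ from $I+K$.

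By Lemma~\ref{lem:minimal}(iii) the class $\cl(I/M')$ is minimal. If $N$ is the model enumerated by the first term of $K$, then
\[
\cl(I/N)\subseteq\cl(I/K)\subseteq\cl(I/M'K)=\cl(I/M').
\]
The first set is a class, so all four are equal, and $I$ is optimal. Finally, an automorphism moves the first term of $I$ to $b$.
\end{proof}

\subsection{Two properties of optimal sequences}

For the rest of this section we fix an optimal sequence, and call the sequences of the same type its \emph{copies}. We write $\fc$ for the minimal class which equals $\cl(J/K)$ whenever $J\lhd K$ are copies.

The first property is that copies with the same Lascar strong type are connected by concatenations.

\begin{proposition}\label{prop:zigzag}
Let $J,J'$ be copies with $J\equiv_N J'$ for some model $N$. Then there are copies $E,K,E'$ with
\[
E\lhd J,\qquad E\lhd K,\qquad E'\lhd K,\qquad E'\lhd J'.
\]
\end{proposition}
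\begin{proof}
Choose $E\lhd J$, so that $\cl(E/J)=\fc$. By Corollary~\ref{cor:extension} we may move $E$ over $J$ and assume that $\cl(E/JN)\subseteq\fc$. Choose $E'$ with $E'J'\equiv_N EJ$; then $E'\lhd J'$. By Corollary~\ref{cor:unavoidable} there is $K\equiv_E J$ such that $\tp(K/NEE')$ is finitely satisfiable in $N$. Then $E\lhd K$. Since $E\equiv_N E'$, we obtain $E\equiv_K E'$ from~\eqref{eq:split}, and so $E'\lhd K$.
\end{proof}

The second property is that an optimal sequence becomes an ordinary Morley sequence over a suitable model, and that the class $\fc$ permits this model. We first look at the sets which $\fc$ permits in general.

\begin{lemma}\label{lem:permitted}
Let $J$ be a copy and let $\cl(J/B)\subseteq\fc$. Then $J$ is $B$-indiscernible. Moreover, if $J+K$ is $B$-indiscernible, then $\cl(J/BK)\subseteq\fc$.
\end{lemma}
\begin{proof}
Choose $L$ with $J\lhd L$. Since $J$ is $L$-indiscernible, $\fc=\cl(J/L)$ contains no formula saying that $y$ distinguishes two increasing tuples from $J$. This gives the first statement.

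For the second, suppose that $\varphi(u;v,b)$ holds, where $u$ and $v$ are finite initial segments of $J$ and $K$, and $b$ is from $B$. Let $v'$ be the segment of $J$ which directly follows $u$ and has the same length as $v$. By $B$-indiscernibility $\varphi(u;v',b)$ holds. As $\cl(J/B)\subseteq\cl(J/L)$, there is a tuple $l$ from $L$ such that $\varphi(u;v',l)$ holds. Using the indiscernibility of $J+L$, we can shift $v'$ into $L$, and $l$ further along $L$, while keeping $u$ fixed. Thus $\varphi$ belongs to $\cl(J/L)=\fc$.
\end{proof}

\begin{proposition}\label{prop:morley}
Let $J$ be a copy. There are a model $M$ with $\cl(J/M)\subseteq\fc$ and a global type $q$, finitely satisfiable in $M$, such that $J$ is a Morley sequence in $q$ over $M$.
\end{proposition}
\begin{proof}
We build a chain of models $M_j$ with $\cl(J/M_j)\subseteq\fc$, starting from any such model $M_0$. Given $M_j$, the sequence $J$ is $M_j$-indiscernible by Lemma~\ref{lem:permitted}. Choose $K_j$ such that $J+K_j$ is $M_j$-indiscernible. The same lemma gives $\cl(J/M_jK_j)\subseteq\fc$, and Corollary~\ref{cor:extension} provides a model $M_{j+1}\supseteq M_jK_j$ with $\cl(J/M_{j+1})\subseteq\fc$.

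Let $M=\bigcup_jM_j$. Then $\cl(J/M)\subseteq\fc$, and $J=(b_n)_{n<\omega}$ is $M$-indiscernible. A formula in $\tp(b_n/Mb_{<n})$ has its parameters in $M_jb_{<n}$ for some $j$. It is then satisfied by the first term of $K_j$, which lies in $M$. The types $\tp(b_n/Mb_{<n})$ form an increasing chain by indiscernibility, so their union is finitely satisfiable in $M$. Let $q$ be a global extension of this union which is finitely satisfiable in $M$.
\end{proof}

\section{On Lascar strong types}\label{sect:lascar}

In this section $T$ is $\NSOP_1$.

\subsection{From models to arbitrary sets}

We again fix an optimal sequence with class $\fc$, and in addition a tuple $h$. For $h$-indiscernible copies $J,K$ we write
\[
J\to_h K\quad\text{if there is } K'\equiv_h K \text{ with } J\lhd K'.
\]
This relation depends only on $\tp(J/h)$ and $\tp(K/h)$. We are going to show that it is an equivalence relation, which allows us to contract the chains provided by Proposition~\ref{prop:zigzag} to a single step.

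\begin{lemma}\label{lem:amalgam}
Let $N$ be a model, and let $J,K$ be $Nh$-indiscernible copies with $J\equiv_N K$ and $\cl(J/N)\subseteq\fc$. Then $J\to_h K$.
\end{lemma}
\begin{proof}
Apply Corollary~\ref{cor:unavoidable} to the model given by Proposition~\ref{prop:morley}. We obtain a model $M$ such that $\tp(M/NJKh)$ is finitely satisfiable in $N$, and such that $J$ is a Morley sequence over $M$ in a global $M$-invariant type $q$. By~\eqref{eq:split} we have $J\equiv_M K$, so $K$ is a Morley sequence in $q$ over $M$ as well. If $u,u'$ are increasing tuples of the same length from $J$, then $uh\equiv_N u'h$, and hence $uh\equiv_M u'h$ by~\eqref{eq:split}. Thus $J$ is $Mh$-indiscernible, and the same is true of $K$.

Extend $J$ to an $Mh$-indiscernible sequence of length $\omega\cdot\omega$. This is again a Morley sequence in $q$ over $M$. Its blocks of length $\omega$ therefore form a Morley sequence in $q^{(\omega)}$ which starts with $J$, and all of them have the same type over $Mh$. By Theorem~\ref{thm:KR}(i) we get $h\ind^K_M J$. In the same way, $h\ind^K_M K$.

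Let $K'$ realise the restriction of $q^{(\omega)}$ to $MJ$. Then $J+K'$ is a Morley sequence in $q$, so $J\lhd K'$. Moreover $K'\ind^K_M J$, and hence $J\ind^K_M K'$ by Theorem~\ref{thm:KR}(ii). As $K'\equiv_M K$, we can choose $h'$ with $h'K'\equiv_M hK$; then $h'\equiv_M h$ and $h'\ind^K_M K'$. Theorem~\ref{thm:KR}(iii) yields $h''$ with $h''\equiv_J h$ and $h''K'\equiv h'K'\equiv hK$. Let $K''$ be the image of $K'$ under an automorphism which fixes $J$ and sends $h''$ to $h$. Then $J\lhd K''$ and $K''\equiv_h K$.
\end{proof}

\begin{lemma}\label{lem:equivalence}
The relation $\to_h$ is an equivalence relation on the $h$-indiscernible copies.
\end{lemma}
\begin{proof}
It is reflexive, since an $h$-indiscernible sequence can be extended to one of length $\omega+\omega$. We claim that
\begin{equation}\label{eq:euclid}
J\to_h L\ \text{ and }\ K\to_h L\quad\text{imply}\quad J\to_h K .
\end{equation}
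After moving $J$ and $K$ by automorphisms fixing $h$, we may assume that $J\lhd L$ and $K\lhd L$. Using Lemma~\ref{lem:extraction}(i), replace $J$ by an $Lh$-indiscernible sequence modelled on $J$ over $Lh$. Since $J$ was indiscernible over $h$ and also over $L$, this changes neither its type over $h$ nor its type over $L$. Do the same with $K$. Now let $N$ be the model enumerated by the first term of $L$. From $J\lhd L$ and $K\lhd L$ we get $J\equiv_N K$ and $\cl(J/N)\subseteq\fc$. So Lemma~\ref{lem:amalgam} proves the claim.

Taking $J=L$ in~\eqref{eq:euclid} shows that $\to_h$ is symmetric. Given symmetry, \eqref{eq:euclid} is transitivity.
\end{proof}

\begin{proposition}\label{prop:linked}
Let $J,K$ be $h$-indiscernible copies with $J\eqL K$. Then $J\to_h K$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:zigzag} there are copies $J=J_0,\dots,J_r=K$ such that $J_i\lhd J_{i+1}$ or $J_{i+1}\lhd J_i$ for each $i<r$. For each $i$ choose an $h$-indiscernible sequence $J_i^*$ modelled on $J_i$ over $h$, where we take $J_0^*=J$ and $J_r^*=K$. All of these are copies.

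We claim that $J_i\lhd J_j$ implies $J_i^*\to_h J_j^*$. By compactness it suffices to do the following for each $n$: given formulas over $h$ satisfied by the first $n$ terms of $J_i^*$ and of $J_j^*$, respectively, find solutions $u$ and $v$ such that $uv$ has the type of $2n$ consecutive terms of a copy. By the choice of $J_i^*$ and $J_j^*$, there are solutions $u$ and $v$ which are increasing tuples from $J_i$ and from $J_j$. These are as required, because $J_i+J_j$ is indiscernible.

The statement now follows from Lemma~\ref{lem:equivalence}.
\end{proof}

\subsection{The independence theorem and the diameter}

\IndependenceThm*
\begin{proof}
Let $f$ be a strong automorphism with $f(a')=a$. Then $f(J)$ is an $a$-indiscernible copy of $I$, and $I\eqL J\eqL f(J)$. By Proposition~\ref{prop:linked}, applied with $h=a$, there is $K\equiv_a f(J)$ with $I\lhd K$. Since also $I\lhd J$, some automorphism fixes $I$ and sends $K$ to $J$. Let $a''$ be the image of $a$ under it. Then $a''\equiv_I a$, and
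\[
a''J\equiv aK\equiv af(J)\equiv a'J. \qedhere
\]
\end{proof}

\MainThm*
\begin{proof}
Extend $a$ to a tuple $b$ enumerating a model. By Theorem~\ref{thm:existence} there is an optimal sequence $I$ with first term $b$. Let $f$ be a strong automorphism with $f(a)=a'$, put $I'=f(I)$, and let $h$ enumerate a model $M$ over which $I'$ is indiscernible.

Choose $L$ with $I\lhd L$. We may assume that $L$ is $h$-indiscernible: otherwise we replace it by an $Ih$-indiscernible sequence modelled on it over $Ih$, which does not change its type over $I$. As $I'\eqL I\eqL L$, Proposition~\ref{prop:linked} gives $I'\to_h L$. Applying an automorphism which fixes $h$, we obtain $J\equiv_M I'$ with $J\lhd L$.

Since $I\lhd L$ and $J\lhd L$, we have $I\equiv_N J$, where $N$ is the model enumerated by the first term of $L$. Let $c$ be the subtuple of the first term of $J$ which corresponds to $a$. Then $a\equiv_N c\equiv_M a'$.

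Hence $x\eqL x'$ is equivalent to $d(x,x')\leq 2$, which is type-definable.
\end{proof}

\subsection{Definable groups}

For a group $G$ definable over $A$, we write $G^{00}_A$ for its smallest subgroup of bounded index which is type-definable over $A$, and $G^{000}_A$ for its smallest $A$-invariant subgroup of bounded index. Clearly $G^{000}_A\subseteq G^{00}_A$. The passage from Lascar strong types to these subgroups by means of an affine sort is due to Gismatullin and Newelski~\cite{GismatullinNewelski}; we include the short argument.

\begin{corollary}\label{cor:groups}
If $G$ is a group definable over $A$ in an $\NSOP_1$ theory, then $G^{00}_A=G^{000}_A$.
\end{corollary}
\begin{proof}
Add a new sort $X$ carrying a regular action of $G$ and no further structure. Once a point of $X$ is named, $X$ is just a definable copy of $G$, so the new theory is $\NSOP_1$. For $x,x'\in X$, the map which sends $gx$ to $gx'$ and fixes the old sorts is an automorphism. Hence
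\[
Y=\{g\in G\mid gx\eqL x\}
\]
does not depend on $x\in X$, and it follows that $Y$ is a subgroup. Its orbits on $X$ are the Lascar strong types, so it has bounded index. By Theorem~\ref{thm:main} it is type-definable over $Ax$, and therefore over $A$ in the original theory. Thus $G^{00}_A\subseteq Y$. On the other hand, the orbits of $G^{000}_A$ on $X$ are the classes of an $A$-invariant equivalence relation with boundedly many classes. So $Y\subseteq G^{000}_A$.
\end{proof}

\section{A question of Hanson}\label{sect:hanson}

We return to arbitrary theories. The only set-theoretic tools in Sections~\ref{sect:classes} and~\ref{sect:optimal} were the axiom of choice and the Erd\H{o}s--Rado theorem, so no large cardinal is involved in the following proof.

\BasedThm*
\begin{proof}
Extend $a$ to a tuple $b$ enumerating a model, and let $J$ be an optimal sequence with first term $b$, as provided by Theorem~\ref{thm:existence}. For a copy $K$ of $J$, let $K^-$ be the sequence of those subtuples of its terms which correspond to $a$. Put $I=J^-$.

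Suppose that $d(I,I')\leq n$. Then $I'=f_n\cdots f_1(I)$ for automorphisms $f_i$ each of which fixes a model pointwise. Put $J_0=J$ and $J_i=f_i(J_{i-1})$. By Proposition~\ref{prop:zigzag}, $J_i$ can be reached from $J_{i-1}$ in four steps of adjacency. Since $K\lhd L$ implies $K^-\lhd L^-$, the sequence $I'=J_n^-$ can be reached from $I$ in $4n$ steps. Hence $I$ is based on $A$, and the last statement follows from Theorem~\ref{thm:Hanson}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BYC}
I.~Ben~Yaacov and A.~Chernikov.
An independence theorem for $\mathrm{NTP}_2$ theories.
\emph{J. Symb. Log.}, 79(1):135--153, 2014.

\bibitem{CLPZ}
E.~Casanovas, D.~Lascar, A.~Pillay, and M.~Ziegler.
Galois groups of first order theories.
\emph{J. Math. Log.}, 1(2):305--319, 2001.

\bibitem{DKR}
J.~Dobrowolski, B.~Kim, and N.~Ramsey.
Independence over arbitrary sets in $\NSOP_1$ theories.
\emph{Ann. Pure Appl. Logic}, 173(2):103058, 2022.

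\bibitem{DzamonjaShelah}
M.~D\v{z}amonja and S.~Shelah.
On $\lhd^*$-maximality.
\emph{Ann. Pure Appl. Logic}, 125:119--158, 2004.

\bibitem{FellerPinsker}
R.~Feller and M.~Pinsker.
Decidability of interpretability.
Preprint, arXiv:2602.02302, 2026.

\bibitem{GismatullinNewelski}
J.~Gismatullin and L.~Newelski.
G-compactness and groups.
\emph{Arch. Math. Logic}, 47(5):479--501, 2008.

\bibitem{Hanson}
J.~E. Hanson.
Bounded ultraimaginary independence and its total Morley sequences.
\emph{Model Theory}, 3(1):39--69, 2024.

\bibitem{HKP}
E.~Hrushovski, K.~Krupi\'nski, and A.~Pillay.
On first order amenability.
arXiv:2004.08306.

\bibitem{Ivanov}
A.~A. Ivanov.
A countably categorical theory which is not G-compact.
\emph{Siberian Adv. Math.}, 20(2):75--82, 2010.

\bibitem{KaplanRamsey}
I.~Kaplan and N.~Ramsey.
On Kim-independence.
\emph{J. Eur. Math. Soc.}, 22(5):1423--1474, 2020.

\bibitem{KimPillay}
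B.~Kim and A.~Pillay.
Simple theories.
\emph{Ann. Pure Appl. Logic}, 88:149--164, 1997.

\bibitem{Lascar}
D.~Lascar.
On the category of models of a complete theory.
\emph{J. Symb. Log.}, 47(2):249--266, 1982.

\bibitem{LascarICM}
D.~Lascar.
Automorphism groups of saturated structures; a review.
In \emph{Proceedings of the International Congress of Mathematicians (Beijing, 2002)}, Vol.~II. arXiv:math/0304205.

\bibitem{LascarPoizat}
D.~Lascar and B.~Poizat.
An introduction to forking.
\emph{J. Symb. Log.}, 44(3):330--350, 1979.

\bibitem{MottetPinsker}
A.~Mottet and M.~Pinsker.
Cores over Ramsey structures.
\emph{J. Symb. Log.}, 86(1):352--361, 2021.

\bibitem{MutchnikNSOP2}
S.~Mutchnik.
On $\NSOP_2$ theories.
arXiv:2206.08512.

\bibitem{MutchnikExistence}
S.~Mutchnik.
An $\NSOP_1$ theory without the existence axiom.
Preprint, 2024.

\bibitem{NewelskiDiameter}
L.~Newelski.
The diameter of a Lascar strong type.
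\emph{Fund. Math.}, 176(2):157--170, 2003.

\bibitem{NewelskiDynamics}
L.~Newelski.
Topological dynamics of definable group actions.
\emph{J. Symb. Log.}, 74(1):50--72, 2009.

\bibitem{Shelah}
S.~Shelah.
Simple unstable theories.
\emph{Ann. Math. Logic}, 19(3):177--203, 1980.

\bibitem{TentZiegler}
K.~Tent and M.~Ziegler.
\emph{A Course in Model Theory}.
Lecture Notes in Logic 40. Cambridge University Press, 2012.

\end{thebibliography}

\end{document}
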